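\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb N}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sph}{\mathtt{Sph}}
\newcommand{\ExOM}{\mathtt{ExOM}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\erg}{erg}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Exchangeable oriented matroids]{Exchangeable oriented matroids and limits of order types}
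\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The order type of a finite set in general position in $\bR^d$ records which subsets are cut off by halfspaces. Uniform oriented matroids of rank $d+1$ are the combinatorial abstraction of these set systems. We prove a de Finetti theorem for them in every dimension. The ergodic exchangeable laws, which are also the limits of growing oriented matroids, correspond homeomorphically to \emph{Radon spheres}: families of measurable sets that are closed under complements, satisfy Radon's theorem, and form a topological $d$-sphere in $L^1$. The main step is to show that every scaling limit of the tope graphs of uniform oriented matroids of rank $d+1$ is homeomorphic to $\bS^d$.

In the plane the answer is purely metric. The space of limits of abstract order types is homeomorphic to the Gromov--Hausdorff space of all pointed geodesic $2$-spheres in which every point has an antipode. This provides a unique limit object for every convergent sequence of planar point sets. Goaoc, Hubard, de Joannis de Verclos, Sereni and Volec had shown that probability measures on the plane cannot play this role.
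\end{abstract}

\maketitle

\section{Introduction}

De Finetti's theorem identifies the ergodic exchangeable coin tossing processes with the points of the unit interval. For a number of combinatorial structures the ergodic exchangeable laws have a similarly concrete description: they arise by sampling from a continuous version of the structure. Examples are partitions \cite{King}, hierarchies \cite{FHP}, binary trees \cite{EGW} and interval hypergraphs. For the last of these, Gerstenberg \cite{Ger} showed that one samples from a compact set of subintervals of $[0,1]$, and he used such sets to describe the limits of several ordered structures. All these examples are governed by a linear order. In this paper we treat the higher-dimensional counterpart of a linear order, the order type, where halfspaces take the place of intervals.

Fix $d\ge2$ and write $[n]=\{1,\dots,n\}$. We encode a subset of a finite set $E$ as a vector in $\{\pm1\}^E$, and $\one$ denotes the constant vector $1$. For $T\subseteq\{\pm1\}^E$ and $F\subseteq E$ let $T_{|F}$ be the set of restrictions to $F$. The set $F$ is \emph{shattered} if $T_{|F}=\{\pm1\}^F$.

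\begin{definition}\label{def:OM}
Let $\#E=n\geq1$. A set $T\subseteq\{\pm1\}^E$ is an \emph{oriented matroid} of size $n$ if $T=-T$, no set of $d+2$ elements is shattered, and
\[
\#T=\Phi(n):=2\sum_{i=0}^d\binom{n-1}{i}.
\]
Its elements are called \emph{topes}. If $\one\in T$, then $T$ is an \emph{abstract order type}.
\end{definition}

For $n\le d+1$ the only example is $\{\pm1\}^E$. For $n\ge d+1$, a theorem of G\"artner and Welzl \cite{GW} says that these sets are exactly the tope sets of the uniform oriented matroids of rank $d+1$ in the sense of \cite{BLSWZ}. We consider no other oriented matroids. The class is closed under restriction and relabeling. The traces of halfspaces on $n$ points in general position in $\bR^d$ form an abstract order type, the \emph{order type} of the points. The \emph{tope graph} joins two topes if they differ in one coordinate. Its path metric is the Hamming metric \cite[Section 4.2]{BLSWZ}.

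An \emph{exchangeable oriented matroid} is a process $(T_n)_{n\in\bN}$ such that $T_n$ is an oriented matroid on $[n]$, $(T_{n+1})_{|[n]}=T_n$, and the law of $T_n$ is invariant under permutations of $[n]$. Let $\ExOM_d$ be the simplex of their laws, with the weak topology, and let $\erg(\ExOM_d)$ be the set of ergodic laws.

We next describe the objects to sample from. For a standard Borel probability space $(\Omega,\mu)$ let $L(\Omega)$ be the set of measurable functions $\Omega\to\{\pm1\}$ modulo null sets, with the metric $\rho(x,y)=\mu(x\ne y)$. Borrowing Kingman's term, we call a non-empty compact set $X\subseteq L(\Omega)$ a \emph{paintbox}. Choose a countable dense set $X_0\subseteq X$ and Borel representatives of its elements. Given iid points $\omega_1,\omega_2,\dots$ with law $\mu$, put
\[
T_n(X):=\{(x(\omega_1),\dots,x(\omega_n)):x\in X_0\}.
\]
Two functions $x,x'$ differ on this sample with probability at most $n\rho(x,x')$. Hence for every fixed $x\in X$,
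\begin{equation}\label{eq:fixed}
(x(\omega_1),\dots,x(\omega_n))\in T_n(X)\quad\text{almost surely}.
\end{equation}
In particular, the choices affect $T_n(X)$ only on a null event.

\begin{definition}
A paintbox $X$ has the \emph{Radon property} if $T_{d+2}(X)\ne\{\pm1\}^{d+2}$ almost surely. A \emph{Radon $d$-sphere} is a paintbox $X=-X$ that has the Radon property and is homeomorphic to $\bS^d$.
\end{definition}

The halfspaces of $\bR^d$ under a Gaussian measure are an example. A first version of our result reads as follows.

\begin{theorem}\label{thm:intro}
If $X$ is a Radon $d$-sphere, then $(T_n(X))_{n\in\bN}$ is an ergodic exchangeable oriented matroid. Every exchangeable oriented matroid has the law of $(T_n(X))_{n\in\bN}$ for a random Radon $d$-sphere $X$.
\end{theorem}

In Section \ref{sec:main} we add uniqueness, almost sure convergence and the topology of the correspondence. For $d=2$ we also remove the measure space from the statement.

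The closest earlier work is that of Goaoc, Hubard, de Joannis de Verclos, Sereni and Volec \cite{GHJSV}. They introduced limits of planar order types and looked for objects that represent them as graphons represent limits of graphs. A probability measure that charges no line defines a limit, and they proved a projective rigidity theorem for compactly supported measures whose supports have interior points. They also showed that some limits come from no measure, and that others come from many projectively inequivalent ones. The Aldous--Hoover theorem \cite{Kal} and the theory of \cite{CR} do represent every limit, by measurable functions that satisfy the axioms almost everywhere. These functions are far from unique and carry no geometry. Lov\'asz and Szegedy \cite{LS} showed, for graphs, that bounded Vapnik--Chervonenkis dimension leads to limit objects that are compact and finite-dimensional in $L^1$. Section \ref{sec:sampling} follows that idea.

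The difficult part is to determine the topology of the limit. A finite oriented matroid is a cell decomposition of $\bS^d$, by the theorem of Folkman and Lawrence \cite{FL}. This does not pass to the limit formally, because rescaling the tope graph can collapse whole regions of the sphere. We first show that the limit is a cell-like image of $\bS^d$. For $d\geq3$ such an image need not be a manifold, as Bing's dogbone space shows \cite{Dav}. We therefore construct maps in the opposite direction, from the limit onto spheres, by averaging over clusters of points of the same type in the sense of B\'ar\'any and Valtr \cite{BV}. We prove that the finite versions of these maps have acyclic fibres, and enough contractible fibres for the theorems of Bing and Edwards to apply.

The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}. The lemma on averaging maps is proved separately in Section \ref{sec:averaging}. Section \ref{sec:appl} contains applications to point sets and Hilbert's fourth problem, and explains how interval hypergraphs fit in.

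\section{Main results}\label{sec:main}

Let $X\subseteq L(\Omega)$ and $Y\subseteq L(\Omega')$ be paintboxes. A coupling $\lambda$ of the two measures embeds both isometrically in $L(\Omega\times\Omega',\lambda)$. Let $\Delta(X,Y)$ be the infimum over $\lambda$ of their Hausdorff distance. Gluing of couplings shows that $\Delta$ is a pseudometric. The infimum is attained: couplings form a compact set under convergence on measurable rectangles, and the Hausdorff distance is continuous in $\lambda$, as one sees by passing to finite nets.

We identify $X$ and $Y$ if $\Delta(X,Y)=0$, that is, if they coincide under some coupling. Let $\Sph_d$ be the resulting metric space of Radon $d$-spheres, and let $\Law(X)$ be the law of $(T_n(X))_{n\in\bN}$. An oriented matroid on $E$ is regarded as a paintbox over the uniform measure on $E$. As a metric space it is then the vertex set of its tope graph, rescaled to diameter one. Note that $\Delta$ dominates the Gromov--Hausdorff distance.

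\begin{theorem}\label{thm:definetti}
The space $\Sph_d$ is compact, and $X\mapsto\Law(X)$ is a homeomorphism from $\Sph_d$ onto $\erg(\ExOM_d)$. The samples of $X$ are almost surely abstract order types if and only if $\one\in X$.

Every exchangeable oriented matroid $(T_n)_{n\in\bN}$ converges almost surely in $\Delta$ to a random Radon sphere $T_\infty$. Its conditional law given the exchangeable $\sigma$-field is $\Law(T_\infty)$.
\end{theorem}

This contains Theorem \ref{thm:intro}. For oriented matroids $S$ on $[k]$ and $T$ on $E$, with $\#E\geq k$, let $\gamma(S,T)$ be the probability that $T$ induces $S$ on a uniformly chosen $k$-tuple of distinct elements. A sequence $(T^j)$ is \emph{growing} if its sizes tend to infinity. A growing sequence is \emph{$\gamma$-convergent} if $\gamma(S,T^j)$ converges for every $S$.

\begin{theorem}\label{thm:sphere}
Every growing sequence of oriented matroids has a $\Delta$-convergent subsequence, and the possible limits are exactly the Radon $d$-spheres. A growing sequence $(T^j)$ is $\gamma$-convergent if and only if it converges in $\Delta$. If $X$ is its limit, then $\gamma(S,T^j)\to\bP(T_k(X)=S)$ for all $k$ and all $S$ on $[k]$.

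Every Radon $d$-sphere $X$ is a geodesic space of Hausdorff dimension $d$, and there is a homeomorphism $\psi:\bS^d\to X$ with $\psi(-u)=-\psi(u)$.
\end{theorem}

In particular, \emph{every Gromov--Hausdorff limit of growing rescaled tope graphs is homeomorphic to $\bS^d$}. No realizability or non-collapsing assumption is needed. General position is essential: direct sums of two uniform oriented matroids of rank two and equal size have rank four, and their tope graphs converge to a two-dimensional torus.

In the plane, the metric alone determines the limit, and we can say exactly which metrics occur.

\begin{definition}
An \emph{antipodal sphere} is a geodesic metric space $(X,\rho)$ homeomorphic to $\bS^2$ in which every $x$ has a point $x^*$ with
\begin{equation}\label{eq:antipodal}
\rho(x,y)+\rho(y,x^*)=1\quad\text{for all }y\in X.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:plane}
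Let $d=2$. The map $X\mapsto(X,\rho,\one)$ is a homeomorphism from $\{X\in\Sph_2:\one\in X\}$ onto the space of all pointed antipodal spheres, taken up to isometry and with the pointed Gromov--Hausdorff topology.

A growing sequence of abstract order types is $\gamma$-convergent if and only if the rescaled tope graphs, pointed at $\one$, converge in that topology.
\end{theorem}

\section{Proofs}\label{sec:proofs}

We first work with a condition that passes to limits easily. Call a paintbox $X$ \emph{admissible} if $X=-X$, it has the Radon property, and it satisfies the ham sandwich theorem:
\begin{equation}\label{eq:ham}
\text{for all }h_1,\dots,h_d\in L^\infty(\mu)\text{ there is }x\in X\text{ with }\int h_ix\,d\mu=0\text{ for all }i.
\end{equation}
The Borsuk--Ulam theorem holds for every free involution of $\bS^d$. So Radon spheres are admissible. The converse is Proposition \ref{prop:sphere}.

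\subsection{Sampling and compactness}\label{sec:sampling}

A \emph{box} is a product $N_1\times\dots\times N_n\subseteq\Omega^n$ of measurable sets of positive measure. A set of positive measure in $\Omega^n$ has relative measure arbitrarily close to one in suitable boxes, since it can be approximated by finite disjoint unions of boxes.

\begin{lemma}\label{lem:sample}
If $X$ is admissible, then $T_n(X)$ is almost surely an oriented matroid.
\end{lemma}

\begin{proof}
Let $\bP(T_n(X)=T)>0$. Then $T=-T$ by \eqref{eq:fixed}, and $T$ shatters no $(d+2)$-set. Let $T^+=\{t\in T:t_n=1\}$. If $T^+$ shatters $J\subseteq[n-1]$, then $T$ shatters $J\cup\{n\}$. So $\#T^+\le\Phi(n)/2$ by the Sauer--Shelah lemma.

Choose a box in which $\{T_n(X)=T\}$ has relative measure greater than $1-2^{-n}$. For $x\in X$ let $g_i(x)$ be the mean of $x$ on $N_i$. If $s\in\{\pm1\}^n$ satisfies $s_ig_i(x)\ge0$ for all $i$, then $x$ has the pattern $s$ on a part of the box of relative measure at least $2^{-n}$. Hence $s\in T$ by \eqref{eq:fixed}. Given $J\subseteq[n-1]$ with $\#J\le d$, use \eqref{eq:ham} to find $x$ with $g_i(x)=0$ for $i\in J$. Replacing $x$ by $-x$ if necessary, we have $g_n(x)\ge0$. So $T^+$ contains a subcube whose set of free coordinates is $J$.

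For any subset $A$ of a discrete cube, at most $\#A$ sets occur as the free coordinates of a subcube of $A$ \cite{BR}. Indeed, let $A_+$ and $A_-$ be the two sections of $A$ in the last coordinate. By induction, at most $\#(A_+\cup A_-)$ such sets avoid that coordinate and at most $\#(A_+\cap A_-)$ contain it. Therefore $\#T^+\ge\Phi(n)/2$.
\end{proof}

We use two simple properties of $\Delta$. First, suppose that $(x_k)_{k\le N}$ and $(y_k)_{k\le N}$ are $\delta$-nets of $X$ and $Y$, and that their joint laws on $\{\pm1\}^N$ have total variation distance $\tau$. A maximal coupling gives
\begin{equation}\label{eq:nets}
\Delta(X,Y)\le\delta+\tau.
\end{equation}
Second, if $\Delta(X_j,X)\to0$ and we sample from optimal couplings, then
\begin{equation}\label{eq:lsc}
\bP\big(T_n(X)\subseteq T_n(X_j)\big)\to1.
\end{equation}
This holds because a fixed finite subset of $X_0$ produces all of $T_n(X)$ with probability close to one, and each of its members is close to a member of $X_j$.

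For $q,q'\in[-1,1]^\bN$ put $\rho_n(q,q')=\frac1{2n}\sum_{i\le n}|q_i-q'_i|$. For $x\in X_0$ put $\hat x=(x(\omega_i))_{i\in\bN}$.

\begin{lemma}\label{lem:lln}
Let $X$ be admissible and let $\mu(N)>0$. The following hold almost surely.
\begin{enumerate}
\item[(i)] $\eps_n:=\sup_{x,y\in X_0}|\rho_n(\hat x,\hat y)-\rho(x,y)|\to0$.
\item[(ii)] The mean of $\hat x$ over $\{i\le n:\omega_i\in N\}$ converges to the mean of $x$ on $N$, uniformly in $x\in X_0$.
\item[(iii)] $\Delta(T_n(X),X)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sample}, each of the countable classes of sets $\{x\ne y\}$ and $\{x=1\}\cap N$ almost surely has at most $\Phi(n)^2$ traces on $n$ sample points. So (i) and (ii) follow from the uniform law of large numbers of Vapnik and Chervonenkis \cite{VC}. A finite $\delta$-net of $X$ inside $X_0$ gives a $(\delta+\eps_n)$-net of $T_n(X)$, and the joint law of the latter converges to that of the former. Now \eqref{eq:nets} gives (iii).
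\end{proof}

\begin{lemma}\label{lem:compact}
Every growing sequence $(T^j)$ of oriented matroids has a subsequence that converges in $\Delta$ to a paintbox. If $\Delta(T^j,X)\to0$, then $X$ is admissible and $\gamma(S,T^j)\to\bP(T_k(X)=S)$ for all $k$ and all $S$ on $[k]$.
\end{lemma}

\begin{proof}
Let $E_j$ be the ground set of $T^j$. Since $\Phi(n)=O(n^d)$, Haussler's packing lemma (\cite{Hau}, \cite[Section 5.3]{Mat}) shows that every oriented matroid has a $\delta$-net of size at most $C_d\delta^{-d}$ for $0<\delta\leq1$. So there are numbers $N_l$, independent of $j$, and sequences $(t^j_k)_{k\in\bN}$ in $T^j$ whose first $N_l$ terms form a $2^{-l}$-net for every $l$.

Let $\mu_j$ be the law of $(t^j_k(e))_{k\in\bN}$ on $\Omega=\{\pm1\}^\bN$ for uniform $e\in E_j$. Pass to a subsequence with $\mu_j\to\mu$ weakly, and let $X$ be the closure of the coordinate functions in $L(\Omega,\mu)$. The first $N_l$ of them form a $2^{-l}$-net. Thus $X$ is compact, and $\Delta(T^j,X)\to0$ by \eqref{eq:nets}.

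Now suppose $\Delta_j:=\Delta(T^j,X)\to0$, with optimal couplings $\lambda_j$. Clearly $X=-X$. A fixed number of iid elements of $E_j$ are distinct with probability tending to one. So \eqref{eq:lsc} gives the Radon property.

For \eqref{eq:ham} assume $|h_i|\le1$. We use the $d$-sphere $Q(T^j)\subseteq[-1,1]^{E_j}$ described in (Q1) below. It is symmetric, and each of its points differs from a tope in at most $d$ coordinates. The odd map
\[
q\mapsto\Big(\int h_i(\omega)q_e\,d\lambda_j(e,\omega)\Big)_{i\le d}
\]
has a zero on it. Hence some $x_j\in X$ satisfies $|\int h_ix_j\,d\mu|\le2d/\#E_j+2\Delta_j$ for all $i$. An accumulation point of $(x_j)$ satisfies \eqref{eq:ham}.

By Lemma \ref{lem:sample}, the two sets in \eqref{eq:lsc} now have the same cardinality with probability tending to one. They are then equal, which proves the last assertion.
\end{proof}

\subsection{The limits are spheres}

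We recall some topology; see \cite{Dav,Lac}. A non-empty compact metric space is \emph{cell-like} if, when embedded in an absolute neighbourhood retract (ANR), it is null-homotopic in each of its neighbourhoods. A compact polyhedron is cell-like if and only if it is contractible. An inverse limit of compact contractible polyhedra is cell-like. A map is \emph{cell-like} if it is proper and has cell-like fibres. A \emph{near-homeomorphism} is a uniform limit of homeomorphisms. We use the following theorems.

\begin{enumerate}
\item[(T1)] A cell-like map $p:A\to B$ between locally compact ANRs is a homotopy equivalence, and every map from a disc to $B$ is a uniform limit of maps that factor through $p$ \cite{Lac}. This also applies over open subsets of $B$ and, if $p$ is piecewise linear (PL), over subpolyhedra.
\item[(T2)] A cell-like map between closed $d$-manifolds is a near-homeomorphism. See \cite{You} for $d=2$, \cite{Arm,Lac} together with the Poincar\'e conjecture for $d=3$, \cite{Qui} for $d=4$, and \cite{Sie} for $d\ge5$.
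\item[(T3)] The inverse limit of a sequence of compact metric spaces whose bonding maps are near-homeomorphisms is homeomorphic to each of these spaces (Brown \cite{Bro}).
\item[(T4)] Let $f:A\to B$ be a continuous surjection of compact metric spaces. Suppose that for each $\eps>0$ there is a homeomorphism $u$ of $A$ such that $fu$ is $\eps$-close to $f$ and all sets $u(f^{-1}(b))$ have diameter less than $\eps$. Then $f$ is a near-homeomorphism (Bing \cite[Section 5]{Dav}).
\item[(T5)] Let $f$ be a cell-like map from a closed $d$-manifold, $d\ge5$, onto a finite-dimensional metric space $B$. Suppose that any two maps from the $2$-disc to $B$ can be uniformly approximated by maps with disjoint images. Then $f$ is a near-homeomorphism (Edwards \cite[Section 24]{Dav}).
\end{enumerate}

Let $T$ be an oriented matroid on $E$ with $\#E\ge d+1$. Define $Q(T)$ as the union of all faces of $[-1,1]^E$ that have dimension at most $d$ and have all their vertices in $T$. The centres of these faces are the non-zero covectors of $T$. The \emph{carrier} of a point is the smallest face of the cube containing it. We need two standard facts.

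\begin{enumerate}
\item[(Q1)] $Q(T)$ is a PL $d$-sphere. If $\#E=d+1$, it is the boundary of the cube.
\item[(Q2)] If $F\subseteq E$ and $\#F\ge d+1$, the projection $Q(T)\to Q(T_{|F})$ is cell-like.
\end{enumerate}

The barycentric subdivision of $Q(T)$ is the order complex of the non-zero covectors, so (Q1) is the sphericity theorem \cite[Section 4.3]{BLSWZ}. For (Q2) it suffices, by (T1), to delete one element. Every non-zero covector $Y$ of the restriction has an extension. If $(Y,1)$ and $(Y,-1)$ are covectors, so is $(Y,0)$ by elimination, and the converse holds by uniformity. Thus each fibre is a point or a segment.

Let $t\in T$. Call $A\subseteq Q(T)$ \emph{$t$-increasing} if $q\in A$, $q'\in Q(T)$ and $t_eq'_e\ge t_eq_e$ for all $e$ together imply $q'\in A$.

\begin{lemma}\label{lem:star}
A non-empty $t$-increasing compact polyhedron $A\subsetneq Q(T)$ is contractible.
\end{lemma}

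\begin{proof}
After changing signs of coordinates we may assume $t=\one$. Consider the open sets
\[
B=\{q\in Q(T):q_e>a_e\text{ for all }e\in F\},\qquad\emptyset\ne F\subseteq E,\quad a_e\in(-1,1).
\]
We claim that they are contractible. By (Q2) and (T1) we may delete elements outside $F$ until $E=F$ or $\#E=d+1$. If $E=F$, the carrier of each point of $B$ contains $\one$, so $B$ contracts linearly to $\one$. If $\#E=d+1$, a coordinatewise homeomorphism reduces us to $a_e=0$. Then $B$ is the intersection of the boundary of the cube with an open convex cone not containing $0$, and it is homotopy equivalent to that cone.

These sets are closed under finite intersections. By the nerve theorem their finite unions are contractible.

Let $U$ be a neighbourhood of $A$. Since $A\ne Q(T)$, we have $-\one\notin A$. For $q\in A$ take $F=\{e:q_e>-1\}$ and $a_e=q_e-\delta$. As $\delta\downarrow0$, the closures of the corresponding sets $B$ decrease to a subset of $A$. So one of them lies in $U$. By compactness, $A$ lies in a contractible subset of $U$. Hence $A$ is cell-like, and therefore contractible.
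\end{proof}

Let $S$ be an oriented matroid on $[n]$ with $n\ge d+2$. We say that disjoint sets $E_1,\dots,E_n\subseteq E$, each of size at least $d+1$, form a \emph{blow-up of $S$ in $T$} if for every $s\in S$ some tope $t^s\in T$ equals $s_i$ on all of $E_i$, for every $i$.

\begin{lemma}\label{lem:average}
Given a blow-up, the formula $h(q)_i=\frac1{\#E_i}\sum_{e\in E_i}q_e$ defines a PL surjection $h:Q(T)\to Q(S)$. Its fibres are contractible outside a subpolyhedron of $Q(S)$ of dimension at most $d-3$. If $d\le4$, all fibres are contractible.
\end{lemma}

\begin{proof}
See Section \ref{sec:averaging}.
\end{proof}

From now on $X$ is admissible. We choose $X_0$ and its representatives to be closed under negation.

\begin{lemma}\label{lem:clusters}
For each $\eps\in(0,1)$ there are $n\ge\max\{d+2,d/\eps\}$, an oriented matroid $S$ on $[n]$, and disjoint sets $N_1,\dots,N_n\subseteq\Omega$ of positive measure with the following properties.
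\begin{enumerate}
\item[(i)] For every $s\in S$ some $x^s\in X_0$ equals $s_i$ on $N_i$, for every $i$.
\item[(ii)] The measure $\nu=\frac1n\sum_i\mu(\,\cdot\mid N_i)$ satisfies $\rho(x,y)\le\nu(x\ne y)+2\eps$ for all $x,y\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $n$ large, so that also $\bP(\eps_n\le\eps)>0$. For each $S$ and each family $(x^s)_{s\in S}$ in $X_0$, the condition that $x^s(\omega_i)=s_i$ for all $s$ and $i$ defines a product set in $\Omega^n$. By Lemma \ref{lem:sample}, these countably many sets cover almost all of $\Omega^n$. So one of them contains a box in which $\{\eps_n\le\eps\}$ has relative measure at least $1-\eps$.

This box satisfies (i). Its sides are disjoint because $S$ shatters every pair. The measure $\nu$ is the average over the box of the empirical measure of $\omega_1,\dots,\omega_n$. This gives (ii) on $X_0$, and then on $X$ by continuity.
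\end{proof}

Make these choices for every $\eps=1/k$, $k\geq2$. Then fix one sequence $(\omega_i)$ for which Lemmas \ref{lem:sample} and \ref{lem:lln} hold, with part (ii) of the latter holding for all the chosen sets $N_i$. For $m\ge d+1$ put $Q_m=Q(T_m(X))$. Let $Q_\infty\subseteq[-1,1]^\bN$ be the inverse limit, with projections $\pi_m:Q_\infty\to Q_m$. By (Q1), (Q2), (T2) and (T3), the space $Q_\infty$ is homeomorphic to $\bS^d$. Moreover,
\begin{equation}\label{eq:preimage}
\pi_m^{-1}(A)\text{ is cell-like for every contractible subpolyhedron }A\subseteq Q_m,
\end{equation}
since by (Q2) and (T1) it is an inverse limit of contractible polyhedra.

\begin{lemma}\label{lem:f}
There is a cell-like map $f:Q_\infty\to X$ with $f(-q)=-f(q)$ and $f(\hat x)=x$ for $x\in X_0$.
\end{lemma}

\begin{proof}
For $q\in Q_\infty$ let $X_m(q)$ be the set of $x\in X_0$ such that $\pi_m\hat x$ is a vertex of the carrier of $\pi_mq$. These sets are non-empty and decrease in $m$. Carriers have dimension at most $d$, so $X_m(q)$ has diameter at most $\delta_m:=\eps_m+d/m$. Let $f(q)$ be the point common to their closures. Then $f$ is odd and $f(\hat x)=x$.

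Every $x\in X_m(q)$ satisfies $\rho(f(q),x)\le\delta_m$ and $\rho_m(q,\hat x)\le d/m$. Therefore
\begin{equation}\label{eq:compare}
|\rho(f(q),f(q'))-\rho_m(q,q')|\le4\delta_m\quad\text{for all }q,q'\in Q_\infty.
\end{equation}
So $f$ is continuous. Its image is compact and dense, hence equal to $X$.

Let $x\in X$ and $0<r<1$. Choose $x'\in X_0$ with $\rho(x,x')<r/2$, and $m$ with $4\delta_m<r/2$. The polyhedron $A=\{q\in Q_m:\rho_m(q,\hat x')\le r\}$ is contractible by Lemma \ref{lem:star}, applied with $t=\pi_m\hat x'$. By \eqref{eq:compare},
\[
f^{-1}(x)\subseteq\pi_m^{-1}(A)\subseteq f^{-1}\{y:\rho(x,y)<2r\}.
\]
By \eqref{eq:preimage}, every neighbourhood of $f^{-1}(x)$ thus contains a cell-like set that contains $f^{-1}(x)$. Hence $f^{-1}(x)$ is cell-like.
\end{proof}

\begin{proposition}\label{prop:sphere}
Every admissible paintbox is homeomorphic to $\bS^d$.
\end{proposition}

\begin{proof}
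Fix $\eps=1/k$ and the corresponding data of Lemma \ref{lem:clusters}. Let $g(x)\in[-1,1]^n$ be the vector of the means of $x$ on $N_1,\dots,N_n$. We use the maximum norm on $\bR^n$.

For large $m$ the sets $E_i=\{e\le m:\omega_e\in N_i\}$ form a blow-up of $S$ in $T_m(X)$. Let $h_m:Q_m\to Q(S)$ be its averaging map and put $p_m=h_m\pi_m$. For $q\in Q_\infty$ and $x\in X_m(q)$,
\[
|p_m(q)-gf(q)|\le\frac{2d}{\min_i\#E_i}+|p_m(\hat x)-g(x)|+\frac{2\delta_m}{\min_i\mu(N_i)}.
\]
By Lemma \ref{lem:lln},
\begin{equation}\label{eq:uniform}
p_m\to gf\quad\text{uniformly on }Q_\infty.
\end{equation}
In particular $g$ maps $X$ into $Q(S)$, so all but at most $d$ coordinates of $g(x)$ are $\pm1$. If $g(x)=g(y)$, it follows that $\nu(x\ne y)\le d/n$, and hence $\rho(x,y)\le3\eps$. By compactness there is $\eta>0$ such that
\begin{equation}\label{eq:eta}
|g(x)-g(y)|<\eta\quad\Longrightarrow\quad\rho(x,y)<4\eps.
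\end{equation}

\emph{The case $d\le4$.} By Lemma \ref{lem:average} and \eqref{eq:preimage}, the maps $p_m$ are cell-like. By (T2) and \eqref{eq:uniform} there are homeomorphisms $\varphi_j:Q_\infty\to Q(S)$ converging uniformly to $gf$. Choose $a$ such that $|\varphi_j-gf|<\eta/2$ for all $j\ge a$, and put $u=\varphi_a^{-1}\varphi_b$ with $b\ge a$. Then
\[
|gfu-gf|\le|gfu-\varphi_au|+|\varphi_b-gf|<\eta,
\]
so $fu$ is $4\eps$-close to $f$. As $b\to\infty$, the diameters of the sets $\varphi_b(f^{-1}(x))$ tend to zero uniformly in $x$. Since $\varphi_a^{-1}$ is uniformly continuous, so do those of the sets $u(f^{-1}(x))$. As $\eps$ can be arbitrarily small, (T4) applies.

\emph{The case $d\ge5$.} The space $X$ has maps to $d$-dimensional polyhedra with arbitrarily small fibres, so $\dim X\le d$. We check the remaining hypothesis of (T5). Let $\alpha_1,\alpha_2$ be maps from the $2$-disc to $X$. By general position in $Q(S)$ there are PL maps $\beta_i$ with disjoint images and $|\beta_i-g\alpha_i|<\eta/2$. Choose $0<\kappa<\eta/6$ such that these images have distance greater than $6\kappa$. Then choose $m$ with $|p_m-gf|<\kappa$.

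The exceptional subpolyhedron of $h_m$ in Lemma \ref{lem:average} has codimension at least three. So we can move each $\beta_i$ by less than $\kappa$ to miss it. Over its complement $p_m$ is cell-like, by \eqref{eq:preimage}. Hence (T1) gives maps $\tilde\alpha_i$ from the disc to $Q_\infty$ with $|p_m\tilde\alpha_i-\beta_i|<2\kappa$. Then $|gf\tilde\alpha_i-\beta_i|<3\kappa$, so $f\tilde\alpha_1$ and $f\tilde\alpha_2$ have disjoint images. By \eqref{eq:eta}, they are $4\eps$-close to $\alpha_1$ and $\alpha_2$. As $\eps$ can be arbitrarily small, (T5) applies.

In both cases $f$ is a near-homeomorphism, so $X$ is homeomorphic to $Q_\infty$.
\end{proof}

The admissible paintboxes are therefore exactly the Radon spheres, and we can assemble the first two theorems.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
By Lemma \ref{lem:compact} and Proposition \ref{prop:sphere}, subsequential limits exist, are Radon spheres, and give the stated limits of $\gamma$. By Lemma \ref{lem:lln}(iii), every Radon sphere is a limit and is determined by its law. Hence a $\gamma$-convergent sequence has only one subsequential limit, and so it converges.

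A compact Gromov--Hausdorff limit of graphs with edge lengths tending to zero is geodesic. The bound $C_d\delta^{-d}$ on nets passes to the limit, so the Hausdorff dimension is at most $d$. It is at least the topological dimension, which is $d$.

Finally, divide all spaces by the free involution given by negation. The bonding maps and $f$ induce maps of closed $d$-manifolds with the same fibres as before. By (T2) and (T3), the space $X/\pm$ is homeomorphic to $Q_\infty/\pm$ and to $Q_{d+1}/\pm$, which is $\bR\mathrm P^d$. Lifting a homeomorphism $\bR\mathrm P^d\to X/\pm$ to the universal covers gives $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:definetti}]
Every Radon sphere can be approximated by arbitrarily large oriented matroids, so Theorem \ref{thm:sphere} shows that $\Sph_d$ is compact. We have $\Law(X)\in\erg(\ExOM_d)$ by Lemma \ref{lem:sample} and the Hewitt--Savage law. The map $X\mapsto\Law(X)$ is injective by Lemma \ref{lem:lln}(iii). It is continuous by \eqref{eq:lsc}, since all samples of size $n$ have $\Phi(n)$ elements.

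Let $(T_n)$ be exchangeable and let $\mathcal F_n$ be the $\sigma$-field of events invariant under permutations of $[n]$. For $S$ on $[k]$ and $n\ge k$ we have $\gamma(S,T_n)=\bP(T_k=S\mid\mathcal F_n)$. This converges almost surely to $\bP(T_k=S\mid\mathcal F_\infty)$, where $\mathcal F_\infty=\bigcap_n\mathcal F_n$ is the exchangeable $\sigma$-field. By Theorem \ref{thm:sphere}, $T_n$ converges almost surely to a Radon sphere $T_\infty$, and $\Law(T_\infty)$ is the conditional law given $\mathcal F_\infty$. If the process is ergodic, this conditional law is its law. So the map is onto, and it is a homeomorphism by compactness.

The assertion about $\one$ follows from \eqref{eq:fixed} in one direction and from Lemma \ref{lem:lln}(iii) in the other.
\end{proof}

\subsection{The plane}

In this subsection $d=2$.

\begin{lemma}\label{lem:planar}
Let $X=-X$ be a paintbox that is geodesic and homeomorphic to $\bS^2$.
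\begin{enumerate}
\item[(i)] $X$ has the Radon property.
\item[(ii)] For all $x_1,\dots,x_4\in X$ there is $s\in\{\pm1\}^4$ with $\mu\big((x_1,\dots,x_4)\in\{s,-s\}\big)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point on a geodesic from $x$ to $y$ agrees with $x$ almost everywhere on $\{x=y\}$. So a geodesic from $x$ to $y$ is disjoint from one from $x'$ to $y'$ whenever $\mu(x=y=-x'=-y')>0$. By the Hanani--Tutte theorem \cite{Tut}, a non-planar graph has no continuous map to $\bS^2$ under which all pairs of vertex-disjoint edges have disjoint images. If (i) or (ii) fails, we obtain such a map by sending edges to geodesics.

If (i) fails, there are a box $N_1\times\dots\times N_4$ and points $x^s\in X_0$, $s\in\{\pm1\}^4$, with $x^s=s_i$ on $N_i$. Use these points as the vertices of the graph of the $4$-cube, which is non-planar. Two vertex-disjoint edges have opposite constant values in some coordinate $i$, and $N_i$ shows that their geodesics are disjoint.

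If (ii) fails, use the graph on the pairs $(a,i)\in\{\pm1\}\times[4]$ in which pairs with different second entries are adjacent. It has $8$ vertices and $24$ edges, so it is non-planar. Send $(a,i)$ to $ax_i$. Given two vertex-disjoint edges, there is $s$ with $as_i=1$ at both ends of the first and $as_i=-1$ at both ends of the second. The set where $(x_1,\dots,x_4)=\pm s$ has positive measure, so their geodesics are disjoint.
\end{proof}

The next lemma uses a theorem of Lins \cite{Lin}. For an Eulerian graph embedded in the projective plane, the maximum number of edge-disjoint one-sided cycles equals the minimum number of times that a one-sided closed curve avoiding the vertices meets the graph.

\begin{lemma}\label{lem:embed}
Every antipodal sphere $X$ has an isometric embedding $\iota$ into some $L(\Omega)$ with $\iota(x^*)=-\iota(x)$.
\end{lemma}

\begin{proof}
By \eqref{eq:antipodal}, the point $x^*$ is unique and $x\mapsto x^*$ is a free isometric involution. The quotient $P$ is a projective plane with the geodesic metric $\min\{\rho,1-\rho\}$. Let $F=F^*\subseteq X$ be finite.

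\emph{Step 1: a triangulation containing geodesics.} Any finite subset of $P$ lies in a finite embedded graph that contains a geodesic between any two points of the subset. To see this, add the geodesics one at a time, keeping the edges of the graph geodesic segments. Follow the new geodesic until it first meets a closed edge not yet used. Replace the part up to its last visit to that edge by the corresponding segment of the edge, and continue from there. This does not change the length, and each edge is used at most once. So the union is again a finite graph.

Enlarge $F$ to a finite invariant set $F'$ which divides a geodesic between any two points of $F$ into pieces shorter than $1/2$. Apply the construction to the image of $F'$ in $P$. Finite graphs in surfaces are tame, so the graph lies in the $1$-skeleton of a triangulation of $P$ that has the image of $F'$ among its vertices. Lift this triangulation to $X$ and give each edge $uv$ the weight $\rho(u,v)$. Any two points $x,y\in F$ are then joined by an edge path of weight $\rho(x,y)$. Every one-sided closed walk in $P$ has weight at least one, since it lifts to a walk from some $v$ to $v^*$.

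\emph{Step 2: random cuts.} Fix $N\in\bN$. In the dual graph on $P$, replace the dual of each edge of weight $\ell$ by $2\lceil N\ell\rceil$ parallel edges. The resulting graph is Eulerian. A one-sided closed curve avoiding its vertices traces out a one-sided closed walk in the triangulation, and so meets the graph at least $2N$ times. By Lins' theorem there are $2N$ edge-disjoint one-sided cycles.

Each of these cycles lifts to a Jordan curve whose two sides are exchanged by $*$. It thus defines a $\pm1$-valued function $w$ on the vertices with $w(v^*)=-w(v)$. For a uniformly chosen cycle and every edge $uv$,
\[
\bP(w(u)\ne w(v))\le\rho(u,v)+1/N.
\]
Let $N\to\infty$ along a subsequence and sum along the paths of Step 1. We obtain a random odd function $w$ on $F$ with $\bP(w(x)\ne w(y))\le\rho(x,y)$. Since
\[
\bP(w(x)\ne w(y))+\bP(w(y)\ne w(x^*))=1=\rho(x,y)+\rho(y,x^*),
\]
all these inequalities are equalities.

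Finally let $F$ increase to a countable dense set $D$, and take a weak limit point of the laws of $w$ on $\Omega=\{\pm1\}^D$. The coordinate functions embed $D$ isometrically, and the embedding extends to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
A Radon $2$-sphere is geodesic by Theorem \ref{thm:sphere}, and it satisfies \eqref{eq:antipodal} with $x^*=-x$. So the map is well defined. It is continuous, and its domain is closed in $\Sph_2$ and hence compact.

Let $(X,\rho,o)$ be a pointed antipodal sphere and take $\iota$ from Lemma \ref{lem:embed}. The map $x\mapsto\iota(x)\iota(o)$ is again an odd isometric embedding, and it sends $o$ to $\one$. Its image is a Radon sphere by Lemma \ref{lem:planar}(i). This proves surjectivity.

For injectivity, let $\iota$ and $\iota'$ be isometries from $X$ onto Radon spheres over $(\Omega,\mu)$ and $(\Omega',\mu')$, both sending $o$ to $\one$. They are odd, since functions at distance one are negatives of each other. Together they give an odd isometric embedding of $X$ over the disjoint union of $\Omega$ and $\Omega'$ with the measure $(\mu+\mu')/2$.

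Let $F\subseteq X$ be finite with $o\in F$. Let $W\subseteq\{\pm1\}^F$ consist of those $w$ for which $w$ or $-w$ has positive probability under the joint law of $(\iota(x))_{x\in F}$ or of $(\iota'(x))_{x\in F}$. Lemma \ref{lem:planar}(ii), applied to the combined embedding, shows that $W$ shatters no four-element set.

We now use the polynomial argument of \cite{Smo}. If a pattern $s$ is missing on a four-element set $A$, then $\prod_{x\in A}(1+s_xw_x)$ vanishes on $W$. So every monomial of degree at least four can be reduced, and every function on $W$ is a polynomial of degree at most three. As $W=-W$, every even function on $W$ is a linear combination of $1$ and the products $w_xw_y$. Such a product has expectation $1-2\rho(x,y)$ under both joint laws. So the two laws agree on even functions. Both are concentrated on $\{w_o=1\}$, hence they are equal. By \eqref{eq:nets}, the two Radon spheres are at distance zero.

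The map is therefore a homeomorphism. Every subsequential $\Delta$-limit of a growing sequence of abstract order types contains $\one$ and is also a pointed Gromov--Hausdorff limit. So the last assertion follows from injectivity and Theorem \ref{thm:sphere}.
\end{proof}

\section{Fibres of averaging maps}\label{sec:averaging}

We now prove Lemma \ref{lem:average}. From Section \ref{sec:proofs} we use only (T1), (Q1), (Q2) and Lemma \ref{lem:star}. A fibre of $h$ consists of the hyperplanes that cut off prescribed fractions of the clusters. When exactly $d$ clusters are cut, this is the situation of the $\alpha$-ham-sandwich theorem of \cite{BHJ}, extended to oriented matroids in \cite{BHHSW}. We need the topology of the fibres for any number of clusters.

\emph{Acyclic} means having the integral homology of a point. We begin with two lemmas that turn acyclicity into contractibility.

\begin{lemma}\label{lem:PL}
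Let $h:V\to W$ be a simplicial map between closed PL $k$-manifolds, with acyclic fibres.
\begin{enumerate}
\item[(i)] The fibres over points outside the $(k-3)$-skeleton are contractible.
\item[(ii)] If $k\ge3$, $V$ is simply connected, and the fibres over all non-vertices are contractible, then all fibres are contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau$ be a simplex of $W$ of codimension $j$, with dual cell $D$. The fibres over the interior points of $\tau$ are homeomorphic to each other. By a theorem of Cohen \cite[Section 5]{Coh}, $M=h^{-1}(D)$ is a compact $j$-manifold with boundary $h^{-1}(\partial D)$, and it deformation retracts onto the fibre over the barycentre of $\tau$. An acyclic compact manifold of dimension at most two is contractible. This proves (i).

For (ii) let $\tau$ be a vertex. By (T1), the map $\partial M\to\partial D$ is a homotopy equivalence, so $\partial M$ is simply connected. By van Kampen's theorem $\pi_1(M)$ is a free factor of $\pi_1(V)$, and hence trivial. Being acyclic as well, $M$ is contractible.
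\end{proof}

\begin{lemma}\label{lem:level}
Let $d\ge3$ and let $T$ be an abstract order type on $E$, with $\#E\ge d+1$. Let $m(q)$ be the mean of the coordinates of $q$. If $c\in(-1,1)$ is not in $m(T)$, then $\{q\in Q(T):m(q)=c\}$ is simply connected.
\end{lemma}

\begin{proof}
The function $m$ is affine on cubes and non-constant on edges. By the Morse lemma of Bestvina and Brady \cite[Section 2]{BB}, $Q(T)$ arises from the level set, up to homotopy, by coning off the descending links of the vertices above $c$ and the ascending links of those below $c$. Since $Q(T)$ is simply connected, it suffices to show that these links are simply connected. By symmetry we consider only the descending link of a vertex $v\ne-\one$. For $v=\one$ it is the whole link, a $(d-1)$-sphere.

Let $v\ne\pm\one$. In the regular cell complex dual to $Q(T)$, the tope $v$ is a $d$-cell. Its descending link is the nerve of the facets that it shares with topes of smaller mean. Non-empty intersections of these facets are cells, so the link is homotopy equivalent to their union. Ordering the topes by increasing mean gives a linear extension of the tope poset based at $-\one$, and every such extension is a shelling \cite[Section 4.3]{BLSWZ}. So these facets form an initial segment of a shelling of the boundary sphere of $v$. The segment is non-empty and proper, since $v$ has neighbours closer to $-\one$ and neighbours closer to $\one$. Their union is therefore a ball \cite[Section 4.7]{BLSWZ}.
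\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:average}]
By (Q2) and (T1), deleting the elements outside $E_1\cup\dots\cup E_n$ does not change the homotopy types of the fibres. So assume that there are none.

\emph{Step 1: $h$ maps into $Q(S)$.} If one element is chosen from each $E_i$, the restriction of $T$ to these elements contains $S$. It has the same cardinality, so it equals $S$. Let $q\in Q(T)$ and let $s$ be a vertex of the carrier of $h(q)$. Since $s_ih(q)_i>-1$, we can choose $e_i\in E_i$ with $s_iq_{e_i}>-1$. Some vertex of the carrier of $q$ then has the values $s_i$ at the $e_i$, so $s\in S$.

The carrier of $h(q)$ has dimension at most $d$. Otherwise $S$ would contain a $(d+1)$-dimensional subcube and its negative. As $n\ge d+2$, it would shatter $d+2$ elements.

\emph{Step 2: all fibres are acyclic.} Let $y\in Q(S)$ and $K=\{i:|y_i|<1\}$. Put
\[
C=\{q\in Q(T):q_e=y_i\text{ for all }i\notin K,\ e\in E_i\}.
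\]
This is a proper subset of $Q(T)$, since $K\ne[n]$. For $\sigma\in\{+,-,0,*\}^K$ let $C_\sigma$ be the set of $q\in C$ such that, for each $i\in K$, the number $h(q)_i-y_i$ is non-negative, non-positive, zero or unrestricted, according to $\sigma_i$. We show by induction on the number of zeros in $\sigma$ that $C_\sigma$ is acyclic.

If there are no zeros, choose a vertex $s$ of the carrier of $y$ which has the sign $\sigma_i$ whenever $\sigma_i\in\{+,-\}$. Then $C_\sigma$ contains $t^s$ and is $t^s$-increasing. So it is contractible by Lemma \ref{lem:star}.

If $\sigma_i=0$, replace this entry by $+$ and by $-$. This gives two polyhedra whose intersection is $C_\sigma$ and whose union is obtained by replacing the entry by $*$. The two polyhedra and their union are acyclic by induction. By the Mayer--Vietoris sequence, so is $C_\sigma$.

For $\sigma=(0,\dots,0)$ we have $C_\sigma=h^{-1}(y)$. In particular $h$ is surjective.

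\emph{Step 3: contractibility.} Subdivide both cube complexes linearly so that $h$ is simplicial. By Lemma \ref{lem:PL}(i), the fibres outside the $(d-3)$-skeleton are contractible. This completes the proof for $d=2$ and for $d\ge5$. For $d=3$ apply Lemma \ref{lem:PL}(ii).

Let $d=4$. By Lemma \ref{lem:PL}(ii) it suffices to treat one interior point of each edge $\tau$ of the triangulation of $Q(S)$. Some coordinate $y_i$ is non-constant on $\tau$. Choose a value $c$ that it takes on $\tau$ but at no vertex of the triangulation. Then
\[
W=\{y\in Q(S):y_i=c\}\qquad\text{and}\qquad V=h^{-1}(W)
\]
are level sets that avoid all vertices, so they are closed PL $3$-manifolds. The set $V$ is the preimage, under the projection to $Q(T_{|E_i})$, of the level set at $c$ of the mean. The restriction $T_{|E_i}$ contains $\pm\one$. So $V$ is simply connected by Lemma \ref{lem:level}, (Q2) and (T1). After triangulating $h:V\to W$, both parts of Lemma \ref{lem:PL} with $k=3$ show that all its fibres are contractible. One of them lies over an interior point of $\tau$.
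\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Martin boundaries and limits of point sets}

The Martin boundary associated with $\gamma$ is the set of all functions $\lim_j\gamma(\cdot,T^j)$ along $\gamma$-convergent sequences, with the topology of pointwise convergence. Theorems \ref{thm:definetti} and \ref{thm:sphere}, together with the ergodic decomposition, give the following.

\begin{corollary}
The Martin boundary of oriented matroids coincides with $\erg(\ExOM_d)$ and is homeomorphic to $\Sph_d$. The simplex $\ExOM_d$ is a Bauer simplex, affinely homeomorphic to the space of probability measures on $\Sph_d$. Every limit of order types of point sets in $\bR^d$ is represented by a unique Radon $d$-sphere, and this sphere contains $\one$.
\end{corollary}

\begin{example}
Give mass $1/2$, uniformly, to each of two concentric circles, and let the inner radius tend to zero. The resulting limit comes from no planar measure \cite{GHJSV}. Its Radon sphere is defined over the disjoint union of two circles. It consists of the pairs of arcs that have a common central angle and whose half-angles (outer, inner) lie on the polygonal path through $(0,0)$, $(\pi/2,0)$, $(\pi/2,\pi)$ and $(\pi,\pi)$. This is a cylinder closed off by two caps. The cylinder consists of the lines through the vanishing inner circle.
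\end{example}

\begin{remark}
Our order types do not distinguish mirror images, whereas those of \cite{GHJSV} do. An oriented matroid determines its orientation function up to one global sign. If an ergodic law is lifted to an exchangeable law of orientation functions, the average of the lift and its mirror image is the lift with a uniform random sign. By uniqueness of the ergodic decomposition, there is exactly one ergodic lift up to reflection.
\end{remark}

\subsection{Hilbert's fourth problem}

For a probability measure $m$ on $\bS^2$ with a smooth positive density put
\[
\rho_m(u,v)=m\{z:\langle z,u\rangle\langle z,v\rangle<0\}.
\]
Great circles are geodesics of $\rho_m$. This is Busemann's construction of solutions to Hilbert's fourth problem. In dimension two all solutions arise from such Crofton formulas, with more general measures; see \cite{Ale,Amb}.

\begin{corollary}
Under Theorem \ref{thm:plane}, the limits of order types of planar point sets are exactly the pointed Gromov--Hausdorff limits of the spaces $(\bS^2,\rho_m,o)$.
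\end{corollary}

\begin{proof}
The functions $z\mapsto\sgn(\langle z,u\rangle\langle z,o\rangle)$, $u\in\bS^2$, form a paintbox isometric to $(\bS^2,\rho_m)$, in which $o$ corresponds to $\one$. Under the central projection $z\mapsto z/\langle z,o\rangle$ the non-constant ones become the halfplanes of the tangent plane at $o$. So this paintbox is a Radon sphere whose samples are order types of point sets. It is the limit of these samples, and the set of limits of point sets is closed.

Conversely, let $(P_j)$ be a $\gamma$-convergent sequence of point sets in that plane. Surround the points of $P_j$ by disjoint discs so small that moving the points inside them preserves the order type. Choose $m_j$ so that its projection gives each disc mass $(1-1/j)/\#P_j$. The laws of the corresponding Radon spheres converge to the limit of $(P_j)$. Now apply Theorems \ref{thm:definetti} and \ref{thm:plane}.
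\end{proof}

Theorem \ref{thm:plane} also has consequences that do not mention order types. Antipodal spheres form a compact set in the Gromov--Hausdorff topology. Each of them embeds isometrically in $L^1$ and is a limit of tope graphs of simple pseudoline arrangements. Related Crofton formulas were known for smooth Zoll Finsler spheres (see \cite{Sab}) and for Busemann surfaces \cite{CCN}, and Cossarini \cite{Cos} approximates Finsler surfaces by systems of curves. Here neither smoothness nor uniqueness of geodesics is assumed.

\subsection{Interval hypergraphs}

Let $\Omega=[0,1]$ with Lebesgue measure, and let $x_{a,b}$ be $1$ on $(a,b)$ and $-1$ elsewhere. The paintbox
\[
X_\circ=\{\pm x_{a,b}:0\le a\le b\le1\}
\]
is a Radon $2$-sphere. It consists of two copies of the triangle $\{0\le a\le b\le1\}$, each with its diagonal collapsed to a point, glued along the remaining sides. Its samples are the order types of points in convex position.

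The compact subsets of the triangle in \cite{Ger} thus give closed subsets of this one sphere. Sampling from them and adding the singletons produces the ergodic exchangeable interval hypergraphs. Theorem \ref{thm:plane} lists the spaces that replace the doubled triangle when convex position is replaced by any other limit of planar order types. The example also shows the collapsing mentioned in the introduction: for points on a circle, the whole open set of halfplanes missing the circle becomes the single point $-\one$.

\subsection{Outlook}

For $d\ge3$ our limit object is a sphere together with its embedding in $L^1$. We do not know whether the pointed metric alone determines a limit of order types in these dimensions, nor which metrics on $\bS^d$ occur.

By Theorem \ref{thm:sphere}, uniformly random oriented matroids of size $n$ have subsequential scaling limits in law, and all of them are random spheres of Hausdorff dimension $d$. It would be interesting to know whether the limit is unique and whether it is deterministic, already for pseudoline arrangements.

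\end{document}
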